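\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{Remark}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A compactness theorem on the constant $Q/R$-curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed manifold of dimension $5\le n\le 24$, not conformally equivalent to the round sphere. We prove that the conformal metrics with positive scalar curvature $R$ on which $Q/R$ equals a given positive constant form a compact set in $C^\infty$. The same holds in every dimension $n\ge5$ if $g$ is locally conformally flat, or if the Weyl tensor and its gradient have no common zero. The estimates are uniform along a segment of equations ending at the constant $Q$-curvature equation. No positive mass theorem is used.
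\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\ge5$. Write $J=\frac{R}{2(n-1)}$, let $A=\frac1{n-2}(Ric-Jg)$ be the Schouten tensor and let $E$ be its trace-free part. Branson's $Q$-curvature \cite{Branson} is
\begin{align}\label{Q}
Q=-\Delta J-2|E|^2+\omega J^2,\qquad \omega=\frac{n^2-4}{2n}.
\end{align}
The Paneitz operator $P_g$ and the conformal Laplacian $L_g=-\Delta_g+\frac{n-2}2J_g$ describe how $Q$ and $J$ change under a conformal deformation. We study the conformal metrics $\hat g=4u^{\frac4{n-4}}g$ satisfying
\begin{align}\label{eq}
Q_{\hat g}=\frac{n^2-4}{4}\Big(\tau J_{\hat g}+(1-\tau)\frac n2\Big),\qquad J_{\hat g}>0,
\end{align}
where $\tau\in[0,1]$. The unit sphere solves \eqref{eq} for every $\tau$. Any relation $Q=aR+b$ with $a,b\ge0$ and $a+b>0$ takes this form after scaling. For $\tau=0$ the $Q$-curvature is constant. For $\tau=1$ the quotient $Q/R$ is constant; this Yamabe type problem was introduced, and its solvability studied, by Ge-Wang-Wei \cite{GWW}.

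Compactness of the full set of solutions was first studied for the Yamabe equation by Schoen \cite{Schoen}. There it holds for $n\le24$ by Khuri-Marques-Schoen \cite{KMS}, and fails for $n\ge25$ by Brendle \cite{Brendle} and Brendle-Marques \cite{BM}. For $\tau=0$, following the maximum principle of Gursky-Malchiodi \cite{GM}, compactness was proved by G. Li \cite{Li} for $n=5$ and, under a positive mass condition, by Li-Xiong \cite{LX} for $n\le9$. The final result is the following.

\begin{thm}[Gong-Kim-Wei \cite{GKW1}]\label{gkw}
Let $5\le n\le24$. Assume that $(M,g)$ has positive Yamabe invariant, that $Q_g\ge0$ and $Q_g\not\equiv0$, and that $(M,g)$ is not conformally equivalent to the round sphere. Then the conformal metrics with a given positive constant $Q$-curvature form a compact set.
\end{thm}

Wei-Zhao \cite{WZ} gave counterexamples for $n\ge25$. For equations of higher order, see Mazumdar-Premoselli \cite{MP} and Gong-Kim-Wei \cite{GKW2,GKW3}. For $\tau=1$, Lu \cite{Lu} classified the superharmonic entire solutions, and C. Li, Wang and Wei \cite{LWW} constructed blowing up sequences in high dimensions. To our knowledge, compactness for $\tau=1$ was not known in any dimension $n\ge5$. The equation is not of the type treated in the papers on constant $Q$-curvature, since its nonlinear term contains $\Delta u$ and $|\nabla u|^2/u$.

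We prove the following.

\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge5$, be closed, connected and not conformally equivalent to the round sphere. Assume one of the following:
\begin{itemize}
\item[(i)] $n\le24$;
\item[(ii)] $g$ is locally conformally flat;
\item[(iii)] $n\ge25$ and the Weyl tensor satisfies $|W|+|\nabla W|>0$ on $M$.
\end{itemize}
Then for each $l$ there is $C=C(M,g,l)$ such that, for every $\tau\in[0,1]$, every solution of \eqref{eq} satisfies
\begin{align*}
C^{-1}\le u\le C,\qquad \|u\|_{C^l(M)}\le C.
\end{align*}
\end{thm}

We take two ideas from \cite{Li}. The first is that the scalar curvature, whose sign is controlled by the $Q$-curvature equation, can replace the missing maximum principle in the blowup analysis. The second, going back to Schoen, is to set a local Pohozaev identity against a global positivity statement.

We make the first idea quantitative. The function $f=J_{\hat g}-\frac n2$ is nonnegative and solves a second order equation with source $2|E_{\hat g}|^2$. Hence the size of $f$ on the highest bubble controls a weighted $L^2$ norm of $E_{\hat g}$ on all of $M$ (Lemma \ref{weighted}). This one inequality gives the global statement: on a bubble of scale $\mu$, the function $f$ has size at least $\mu^{n-4}$ (Proposition \ref{mass}). It also gives the upper bound near the bubble (Proposition \ref{neck}), so the notion of isolated simple blowup point is not needed. The Pohozaev identity then leads to two quadratic forms in the Taylor coefficients of the metric, which we show to be positive for $n\le24$.

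That the global term is measured by an integral of $|E|^2$, with rigidity from volume comparison, is familiar from the positive mass theorems for the Paneitz operator \cite{HR,GM,HY}. The use of quadratic forms in the Taylor coefficients, and their splitting into spherical modes, comes from \cite{KMS}; see also \cite{GKW1}.

\begin{Remark}
For $\tau=0$ we obtain another proof of known results, including Theorem \ref{gkw}. The cases $0<\tau\le1$ are new. By \cite{WZ}, the bound $24$ in (i) cannot be raised for the family \eqref{eq}. We do not claim that it is optimal for each separate $\tau>0$.
\end{Remark}

We finish with some notation. Put $v=u^{\frac{n-2}{n-4}}$, so that $\hat g=4v^{\frac4{n-2}}g$. The symbols $J,Q,E$ without subscript refer to $\hat g$. The trace-free Hessian is $\mathring\nabla^2$. Constants $c,C>0$ never depend on the solution or on $\tau$.

\section{The Green's representation}

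Theorem \ref{main} does not depend on the choice of $g$ in its conformal class, and it is empty if \eqref{eq} has no solution. So we assume $J_g>0$ and $Q_g>0$. Then the Green's function $G$ of $L_g$ satisfies $c\,d^{2-n}\le G\le C\,d^{2-n}$, where $d$ is the distance.

The first lemma is an elementary sharpening of the positivity of scalar curvature used in \cite{GM,Li}.

\begin{lem}\label{minprinciple}
Let $\hat g$ solve \eqref{eq}, and put $f=J-\frac n2$ and $\Lambda=(2-\tau)\frac{n^2-4}4$. Then $f\ge0$ and
\begin{align}\label{feq}
-\Delta_{\hat g}f+(\Lambda+\omega f)f=2|E|^2,\qquad \omega J\le\Lambda+\omega f\le2\omega J.
\end{align}
\end{lem}
\begin{proof}
The equation is \eqref{Q} combined with \eqref{eq}. We have $\Lambda+\omega f\ge\omega J>0$, so $f$ has no negative minimum. The last inequality follows from $f\ge0$.
\end{proof}

The transformation laws read
\begin{align}
&L_gv=2(n-2)Jv^{\frac{n+2}{n-2}}\ge n(n-2)v^{\frac{n+2}{n-2}},\label{Lv}\\
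&2(n-4)Ju^{\frac n{n-4}}=-\Delta_gu-\frac2{n-4}\frac{|\nabla u|^2}u+\frac{n-4}2J_gu,\label{Ju}\\
&P_gu=8(n-4)Qu^{\frac{n+4}{n-4}}.\label{Pu}
\end{align}
Since $0<Q\le\frac{n^2-4}4J$, the function $u$ solves a linear equation
\begin{align}\label{linear}
P_gu=V\Big(-\Delta_gu+\frac{n-4}2J_gu\Big),\qquad 0\le V\le(n^2-4)u^{\frac4{n-4}}.
\end{align}

\begin{lem}\label{local}
{\rm(a)} Suppose $g$ ranges in a smoothly bounded family of metrics on $B_2$, and $u\le C_0$ there. Then $\|u\|_{W^{4,s}(B_1)}\le C(C_0,s)\|u\|_{L^1(B_2)}$ for $1<s<\infty$.

{\rm(b)} For every geodesic ball $B\subset M$ we have $|B|^{-1}\int_Bv\le C\inf_Bv$.
\end{lem}
\begin{proof}
Part (a) is the interior estimate for \eqref{linear}. For (b), write $v=\int G(\cdot,z)L_gv(z)$ and note that $|B|^{-1}\int_BG(\cdot,z)\le CG(x,z)$ for all $x\in B$ and $z\in M$.
\end{proof}

We will also use the standard fact that nonnegative supersolutions of uniformly controlled second order operators, if bounded in $L^1_{loc}$, are precompact in $L^1_{loc}$.

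\section{Entire solutions}

The next result is due to Lin \cite{Lin} for $\tau=0$. For $\tau=1$ it is due to Lu \cite{Lu}, who applies moving planes to a cooperative system. We give a proof for all $\tau$, using the integral method of Chen-Li-Ou \cite{CLO} and an Obata type argument as in \cite{Vetois,GWW}.

\begin{prop}\label{liouville}
Suppose $\hat g=4u^{\frac4{n-4}}dy^2$ is a smooth metric on $\mathbb R^n$ which solves \eqref{eq} and has $J\ge\frac n2$. If $u(0)=1$ and $\nabla u(0)=0$, then $u=(1+|y|^2)^{-\frac{n-4}2}$.
\end{prop}
\begin{proof}
\emph{Step 1: $\hat g$ extends smoothly to $S^n$.} Let $U$ be the Kelvin transform of $u$ about an arbitrary point, which we move to the origin. It satisfies the same equation, with $J\ge\frac n2$, on $\mathbb R^n\setminus\{0\}$. Put $\alpha=\frac4{n-4}$, $b=\tau\omega(n-4)$ and $z=-\Delta U-bU^{\alpha+1}$. By \eqref{Ju}, $-\Delta U\ge n(n-4)U^{\alpha+1}$, so $z>0$. When \eqref{Ju} is inserted in \eqref{Pu}, the gradient terms cancel in $\Delta z$, and we get
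\begin{align*}
-\Delta U&=z+bU^{\alpha+1},\\
-\Delta z&=\tau n\omega\,U^\alpha(z+bU^{\alpha+1})+2(1-\tau)n^2(n-4)\omega\,U^{2\alpha+1}.
\end{align*}
Both right sides are nondecreasing in $(U,z)$. The first is strictly increasing in $z$, the second in $U$. At infinity $U$ is comparable to $|y|^{4-n}$ and $z=O(|y|^{2-n})$. Hence $U$ and $z$ are the Newtonian potentials of the right sides, plus nonnegative multiples of $|y|^{2-n}$.

For $\lambda<0$ let $U_\lambda,z_\lambda$ be the reflections in $\{y_1=\lambda\}$. On $\Sigma_\lambda=\{y_1<\lambda\}$ put $\phi=(U-U_\lambda)_+$ and $\psi=(z-z_\lambda)_+$. The origin is not in $\Sigma_\lambda$, so the point masses have the favorable sign. With $I$ the Newtonian potential,
\begin{align*}
\phi\le CI(\psi+U^\alpha\phi),\qquad \psi\le CI\big(U^\alpha\psi+(U^{\alpha-1}z+U^{2\alpha})\phi\big).
\end{align*}
Fix $s>\frac n{n-4}$ and apply the Hardy-Littlewood-Sobolev inequality with $\phi\in L^s$ and $\psi\in L^{\frac{ns}{n+2s}}$. It gives $\phi=\psi=0$ as soon as the norms $\|U^\alpha\|_{L^{n/2}}$ and $\|U^{\alpha-1}z+U^{2\alpha}\|_{L^{n/4}}$, taken over $\{\phi+\psi>0\}$, are small. Both norms are finite over $\Sigma_\lambda$, so this applies for $\lambda\ll0$.

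Let $\lambda_0\le0$ be the first position beyond which the plane cannot be moved. If $\lambda_0<0$ and $U\not\equiv U_{\lambda_0}$, the integral equations give $z<z_{\lambda_0}$ and $U<U_{\lambda_0}$ in $\Sigma_{\lambda_0}$. Then the two norms are small for $\lambda$ near $\lambda_0$, a contradiction. So either $U\equiv U_{\lambda_0}$ with $\lambda_0<0$, and then $U$ is smooth and positive at the origin, or $\lambda_0=0$. If the second case occurred for all directions and all centers, $u$ would be radial about every point. It would be constant, against $J>0$. This proves Step 1.

\emph{Step 2.} Write $dy^2=\varphi^{-2}\hat g$. The function $\varphi\ge0$ is smooth on $S^n$. With respect to $\hat g$ it satisfies $\mathring\nabla^2\varphi=-\varphi E$ and $-\Delta\varphi\le J\varphi$. Put $X=\int\langle\nabla f,\nabla\varphi\rangle$. The Bianchi identity
\begin{align}\label{bianchi}
\dv E=\frac{n-1}n\,df
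\end{align}
gives $\int\varphi|E|^2=\frac{n-1}nX$, and \eqref{feq} gives $X=\int\varphi\big(2|E|^2-(\Lambda+\omega f)f\big)$. Therefore
\begin{align*}
\omega\int\varphi Jf\le\int\varphi(\Lambda+\omega f)f=\frac{n-2}nX\le\int\varphi Jf .
\end{align*}
Since $\omega>1$, we get $f=0$, and then $E=0$. So $\hat g$ is a unit round metric, and the conditions at the origin determine $u$.
\end{proof}

\section{A lower bound at the highest blowup point}\label{sec4}

In Sections \ref{sec4}--\ref{sec6} we consider solutions $\hat g_j$ of \eqref{eq} with parameters $\tau_j\to\tau$, such that $v_j(x_j)=\max v_j\to\infty$ and $x_j\to\bar x$. We pass to subsequences freely and usually drop the index $j$.

We use conformal normal coordinates at $x_j$ \cite{LP,Cao,Gunther}. Thus we replace $g$ by a conformal metric $g_j$, equal to $g$ at $x_j$, such that in its normal coordinates on a fixed ball
\begin{align}\label{gauge}
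g_j=\exp(h),\qquad \operatorname{tr}h=0,\qquad h_{ab}x^b=0,\qquad h=O(|x|^2).
\end{align}
The metrics $g_j$ are bounded in every $C^l$, and we may assume $g_j\to g_\infty$. In case (ii) we take $h=0$. From now on $u,v,G$ refer to $g_j$. Put
\begin{align*}
\mu=v(x_j)^{-\frac2{n-2}},\qquad y=\frac x\mu,\qquad \tilde v=\mu^{-\frac{n-2}2}v,\qquad w=\tilde v^{-\frac2{n-2}}.
\end{align*}
Then $\hat g=4\mu^2w^{-2}g_j$, and $v\le C\mu^{-\frac{n-2}2}$ on $M$.

By Lemma \ref{local}(a), the functions $\mu^{\frac{n-4}2}u(\mu y)$ converge in $C^3_{loc}$. The limit is superharmonic and has maximum $1$ at the origin, so it is positive. Hence the convergence is smooth. By Proposition \ref{liouville},
\begin{align}\label{conv}
\mu^{-2}w(\mu y)\to1+|y|^2\quad\text{and}\quad f\to0\quad\text{in }C^\infty_{loc}(\mathbb R^n).
\end{align}
The Green's representation and \eqref{Lv} now give, with $d=d(x_j,\cdot)$,
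\begin{align}\label{lower}
\tilde v\ge c(\mu^2+d^2)^{-\frac{n-2}2},\qquad\text{that is,}\qquad w\le C(\mu^2+d^2)\quad\text{on }M.
\end{align}
The basic quantity is
\begin{align*}
F=\int_{|y|\le2}f\,dy\to0.
\end{align*}
Let $\mathcal Tw=\mathring\nabla^2w+wE_{g_j}$, computed with $g_j$. As $2$-tensors, $\mathcal Tw=wE$.

\begin{lem}\label{weighted}
Let $\theta=2+\frac4n$ and $\chi=(G(x_j,\cdot)/\tilde v)^\theta$. Then
\begin{align}\label{Ebound}
\int_{d\ge2\mu}\chi|E|^2\,dV_{\hat g}\le CF.
\end{align}
Consequently, for every measurable $\Omega\subset\{d\ge2\mu\}$,
\begin{align}\label{Tbound}
\Big(\int_\Omega|\mathcal Tw|\,dV_{g_j}\Big)^2\le C\mu^{4-n}F\int_\Omega d^{\theta(n-2)}\tilde v^{\frac4n}\,dV_{g_j}.
\end{align}
\end{lem}
\begin{proof}
By conformal covariance, $L_{\hat g}(G(x_j,\cdot)/\tilde v)=0$ away from $x_j$. Since $\theta\ge1$, there we have
\begin{align*}
\Delta_{\hat g}\chi\ge\theta\,\frac{n-2}2J\chi=2\omega J\chi\ge(\Lambda+\omega f)\chi.
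\end{align*}
Let $\eta\ge0$ vanish for $|y|\le1$ and equal $1$ outside $\{|y|\le2\}$. Multiply \eqref{feq} by $\eta\chi$ and integrate over $M$. As $f\ge0$,
\begin{align*}
2\int\eta\chi|E|^2\le-\int f\big(\chi\Delta\eta+2\langle\nabla\eta,\nabla\chi\rangle\big)\le CF,
\end{align*}
where the last step uses \eqref{conv}. Moreover,
\begin{align*}
\chi|E|^2dV_{\hat g}=(2\mu)^{n-4}G^\theta\,\tilde v^{-\frac4n}|\mathcal Tw|^2dV_{g_j}.
\end{align*}
So \eqref{Tbound} follows from the Cauchy-Schwarz inequality.
\end{proof}

Let $\bar w(r)$ be the mean of $w$ over $\{|x|=r\}$.

\begin{lem}\label{mean}
There is $c_0>0$ with the following property. If $j$ is large, $2\mu\le\rho\le c_0$ and $F(\rho/\mu)^{n-4}\le c_0$, then
\begin{align}\label{meanest}
\Big|\frac{\bar w(\rho)}{\mu^2+\rho^2}-1\Big|\le o(1)+C\big(F(\rho/\mu)^{n-4}\big)^{\frac12}+C\rho^2\le\frac14,
\end{align}
where $o(1)$ is independent of $\rho$. In addition,
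\begin{align}\label{annulus}
\rho^{-n}\int_{B_{2\rho}}\tilde v\le C\rho^{2-n},\qquad \rho^{-n}\int_{B_{2\rho}\setminus B_\rho}|\mathcal Tw|\le C\big(F(\rho/\mu)^{n-4}\big)^{\frac12}.
\end{align}
\end{lem}
\begin{proof}
If $\bar w(r)\ge r^2/2$, then $\inf_{B_{2r}}\tilde v\le Cr^{2-n}$. In that case Lemma \ref{local}(b), H\"older's inequality and \eqref{Tbound} give \eqref{annulus} at the radius $r$.

By \eqref{gauge}, the mean of $\mathring\nabla^2w(\partial_r,\partial_r)$ over $\{|x|=r\}$ equals $\frac{n-1}n(\bar w''-\bar w'/r)$. Put $r_0=2\mu$. Integration by parts gives
\begin{align*}
\frac{2\bar w(\rho)}{\rho^2}=\Big(\frac1{r_0}-\frac{r_0}{\rho^2}\Big)\bar w'(r_0)+\frac{2\bar w(r_0)}{\rho^2}+\int_{r_0}^\rho\Big(\frac1r-\frac r{\rho^2}\Big)\Big(\bar w''-\frac{\bar w'}r\Big)dr.
\end{align*}
By \eqref{conv}, the first two terms on the right add up to $2(1+\mu^2/\rho^2)(1+o(1))$. Suppose $\bar w\ge r^2/2$ on $[r_0,\rho]$. We sum \eqref{annulus} over dyadic annuli and use \eqref{lower} for the term $wE_{g_j}$. This bounds the integral by $C(F(\rho/\mu)^{n-4})^{1/2}+C\rho^2$, which is the first inequality in \eqref{meanest}. For small $c_0$ the second one holds too, and it improves the assumption $\bar w\ge r^2/2$. The lemma follows by continuity in $\rho$.
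\end{proof}

The next proposition plays the part of the positive mass theorem. It is the only place where the sphere has to be excluded.

\begin{prop}\label{mass}
There is $c>0$ such that $F\ge c\mu^{n-4}$ for large $j$.
\end{prop}
\begin{proof}
Suppose $\mu^{4-n}F\to0$ along a subsequence. Then Lemma \ref{mean} applies with $\rho=c_0$, and by Lemma \ref{local}(b) the functions $\tilde v$ are bounded in $L^1(M)$. So they converge in $L^1$ and almost everywhere. By \eqref{lower}, $w\to w_\infty$ in $L^1(M)$, with $0<w_\infty\le Cd(\bar x,\cdot)^2$ almost everywhere.

By \eqref{Tbound}, $\mathring\nabla^2w_\infty+w_\infty E_{g_\infty}=0$ as distributions on $M\setminus\{\bar x\}$. Since $w_\infty$ is bounded and $n>2$, this holds on $M$. The operator has injective symbol, so $w_\infty$ is smooth.

The metric $\bar g=w_\infty^{-2}g_\infty$ is Einstein on $\{w_\infty>0\}$. Thus
\begin{align*}
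J_{\bar g}=w_\infty\Delta w_\infty-\frac n2|\nabla w_\infty|^2+J_{g_\infty}w_\infty^2
\end{align*}
is locally constant there. The right side vanishes at the zeros of $w_\infty$, since these are minima, and $\bar x$ is such a zero. Hence $\bar g$ is Ricci flat.

The triple $(w_\infty,\nabla w_\infty,\Delta w_\infty)$ satisfies a homogeneous linear system of ordinary differential equations along every curve \cite{BEG}, so it vanishes nowhere. Therefore, at each zero, $\nabla^2w_\infty$ is a positive multiple of $g_\infty$. It follows that there are finitely many zeros, and that $\bar g$ is complete with one asymptotically Euclidean end for each of them. By the Bishop-Gromov theorem $\bar g$ is isometric to $\mathbb R^n$. Then $(M,g)$ is conformally equivalent to the round sphere, a contradiction.
\end{proof}

\section{Upper bound estimates near the blowup point}

\begin{prop}\label{neck}
Suppose $\rho_j\to0$ and $F(\rho_j/\mu)^{n-4}\to0$. Then, uniformly on $\{|x|\le\rho_j\}$,
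\begin{align*}
\frac w{\mu^2+|x|^2}\to1,\qquad x\cdot\nabla\log w-\frac{2|x|^2}{\mu^2+|x|^2}\to0 .
\end{align*}
\end{prop}
\begin{proof}
By \eqref{conv}, it suffices to treat spheres of radii $r=r_j\le\rho_j$ with $r/\mu\to\infty$. Put $w^*(z)=r^{-2}w(rz)$ and $v^*=(w^*)^{-\frac{n-2}2}$. We must show that $w^*\to|z|^2$ in $C^1$ near $\{|z|=1\}$.

By \eqref{annulus}, $v^*$ is bounded in $L^1(B_8)$, so it converges in $L^1(B_4)$. By \eqref{lower} and \eqref{annulus}, the limit of $w^*$ lies between $0$ and $C|z|^2$ and has vanishing trace-free Euclidean Hessian in $B_4\setminus\{0\}$. So it is a multiple of $|z|^2$, and by \eqref{meanest} it equals $|z|^2$. Thus $v^*\to|z|^{2-n}$ in $L^1(B_4)$. The limit is harmonic away from $0$. Hence the nonnegative measures $L\tilde v$, which are invariant under this scaling, satisfy
\begin{align}\label{nomass}
\int_{\Omega}L_{g_j}\tilde v\,dx\to0,\qquad \Omega=\{r/4\le|x|\le7r/2\}.
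\end{align}

We claim that $r^{\frac{n-2}2}v\le C$ on $\{r/3\le|x|\le3r\}$. Otherwise let $x'$ maximize $d(\cdot,\partial\Omega)^{\frac{n-2}2}v$ in $\Omega$, and put $\mu'=v(x')^{-\frac2{n-2}}$. Then $\mu'=o(d(x',\partial\Omega))$, and $v\le Cv(x')$ on $B_{2\mu'}(x')$. By Lemma \ref{local}(a), $v\ge v(x')/2$ on $B_{c\mu'}(x')$. So \eqref{Lv} gives $\int_\Omega L_{g_j}\tilde v\ge c(\mu'/\mu)^{\frac{n-2}2}$. But $\mu'\ge c\mu$, because $v\le C\mu^{-\frac{n-2}2}$ on $M$. This contradicts \eqref{nomass} and proves the claim.

Lemma \ref{local}(a) now applies at the scale $r$. Its estimate is linear in $u$, so it bounds $(v^*)^{\frac{n-4}{n-2}}$ in $W^{4,s}$ on $\{\frac12\le|z|\le2\}$ for every $s$. Hence the convergence holds there in $C^1$.
\end{proof}

\section{A Pohozaev type identity}\label{sec6}

For any vector field $X$ on $M$, \eqref{bianchi} gives
\begin{align}\label{poho}
\int\langle E,\nabla X\rangle\,dV_{\hat g}=\frac{n-1}n\int f\,\dv_{\hat g}X\,dV_{\hat g}.
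\end{align}
We will apply this to a truncated dilation and pass to the limit.

Identify $\mathbb R^n\cup\{\infty\}$ with the unit sphere by means of $g_0=4(1+|y|^2)^{-2}dy^2$. Put $\zeta=\frac{|y|^2-1}{|y|^2+1}$, so that $-\Delta_{g_0}\zeta=n\zeta$ and $\zeta(\infty)=1$. Let $D=\lfloor\frac{n-4}2\rfloor$. Let $\mathcal H$ be the space of symmetric matrices $H(y)$ whose entries are polynomials with terms of degrees $2,\dots,D$, and which satisfy $\operatorname{tr}H=0$ and $H_{ab}y^b=0$. Fix a norm on $\mathcal H$. The following statement is proved in the Appendix.

\begin{prop}\label{forms}
For each $H\in\mathcal H$ there is a function $\sigma$ on $\mathbb R^n\setminus\{0\}$ with the following properties. Let $E_H$ be the derivative at $\epsilon=0$ of the trace-free Schouten tensor of the metric $(1+\epsilon\sigma)4(1+|y|^2)^{-2}\exp(\epsilon H)$.
\begin{itemize}
\item[(a)] $\dv_{g_0}E_H=0$ and $|E_H|_{g_0}\le C(1+|y|)^{D+2}$. Also $E_0=0$.
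\item[(b)] Suppose that $H\ne0$ and $E_H\in L^2(S^n)$, and that $n\le24$ or $\deg H\le3$. Then, with $y\cdot\partial H$ regarded as an endomorphism,
\begin{align*}
\mathcal V(H)=\int_{S^n}\zeta|E_H|^2>0,\qquad \mathcal Y(H)=\int_{S^n}\langle E_H,y\cdot\partial H\rangle>0 .
\end{align*}
\end{itemize}
\end{prop}

Let $H_j\in\mathcal H$ be the Taylor polynomial of degree $D$ of $y\mapsto h(\mu y)$, and put
\begin{align*}
\epsilon^2=F+|H_j|^2\to0 .
\end{align*}
By Proposition \ref{mass}, $\epsilon\ge c\mu^{\frac{n-4}2}$, so $\mu^{D+1}=o(\epsilon)$. Therefore $h(\mu y)/\epsilon$ converges in $C^\infty_{loc}$ to some $H\in\mathcal H$. In the whole chart we have
\begin{align}\label{hbound}
|y\cdot\partial_y h(\mu y)|\le C\epsilon(1+|y|)^{D+1}.
\end{align}

\begin{lem}\label{limit}
We have $E/\epsilon\to E_H$ in $L^2_{loc}(\mathbb R^n)$ and $f/\epsilon^2\to f_\infty\ge0$ in $L^1_{loc}(\mathbb R^n)$. Moreover $E_H\in L^2(S^n)$, $f_\infty\in L^1(S^n)$, and for some $s\ge0$,
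\begin{align}\label{limiteq}
(-\Delta_{g_0}+\Lambda)f_\infty=2|E_H|^2+s\delta_\infty\quad\text{on }S^n,\qquad |H|^2+\int_{|y|\le2}f_\infty\,dy=1.
\end{align}
\end{lem}
\begin{proof}
All norms are taken on fixed balls in the variable $y$, where $\hat g\to g_0$ smoothly. The weak Harnack inequality for \eqref{feq} gives $\|f\|_{L^1}\le C\epsilon^2$. Testing \eqref{feq} with a cutoff gives $\|E\|_{L^2}\le C\epsilon$. Testing with $f$ times a cutoff, and using $\sup f\to0$, gives $\|\nabla f\|_{L^2}=o(\epsilon)$.

The Cotton tensor of $\hat g$ is $d^\nabla E+\frac1n\,df\wedge\hat g$, and it is a constant multiple of $\dv W$. Since $W$ is conformally invariant, the Cotton tensor divided by $\epsilon$ converges smoothly to a limit $\mathcal C_H$, the divergence of the linearized Weyl tensor of $H$. Together with \eqref{bianchi}, this bounds $d^\nabla E$ and $\dv E$ by $C\epsilon$ in $L^2$. By the Weitzenb\"ock formula, $E/\epsilon$ is bounded in $H^1_{loc}$. So it converges in $L^2_{loc}$ to a trace-free tensor $E_\infty$, with $\dv E_\infty=0$ and $d^\nabla E_\infty=\mathcal C_H$.

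The supersolutions $f/\epsilon^2$ converge in $L^1_{loc}$, and the limit satisfies $(-\Delta_{g_0}+\Lambda)f_\infty=2|E_\infty|^2$ on $\mathbb R^n$. A nonnegative supersolution extends across a point as an integrable supersolution. This gives $E_\infty\in L^2(S^n)$, and \eqref{limiteq} with $E_\infty$ in place of $E_H$.

It remains to show that $B=E_\infty-E_H$ vanishes. Since $\dv E_H=0$, the variation in Proposition \ref{forms} changes $J$ by a constant, so $d^\nabla E_H=\mathcal C_H$. Thus $B$ is a trace-free, divergence-free Codazzi tensor on $S^n\setminus\{0,\infty\}$. Simons' identity gives $\Delta|B|\ge n|B|$ there. Because $D+2\le\frac n2$ and $\frac n{n-2}<2$, we have $B\in L^{\frac n{n-2}}(S^n)$. Test the inequality with a function which cuts off the two poles at distance $\delta$. The error is at most $C$ times the $L^{\frac n{n-2}}$ norm of $B$ on the $2\delta$-neighborhood of the poles, and this tends to $0$. Hence $B=0$.
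\end{proof}

\begin{prop}\label{inequality}
The limit satisfies
\begin{align*}
\frac12\mathcal Y(H)+\frac{n-1}{n+\Lambda}\big(2\mathcal V(H)+s\big)\le0 .
\end{align*}
\end{prop}
\begin{proof}
Put $T=\epsilon^{-\frac2{n-2}}$. Then $FT^{n-4}\le\epsilon^{\frac4{n-2}}\to0$. Also $\mu T\le C\mu^{\frac2{n-2}}\to0$, since $\epsilon\ge c\mu^{\frac{n-4}2}$. So Proposition \ref{neck} holds on $\{|y|\le T\}$. There $dV_{\hat g}$ is comparable to $(1+|y|)^{-2n}dy$, and $\chi\ge c$. By \eqref{Ebound},
\begin{align}\label{tail}
\int_{2\le|y|\le T}|E|^2dV_{\hat g}\le C\epsilon^2.
\end{align}

Use \eqref{poho} with $X=\eta(|y|/T)\,y\cdot\partial_y$, where $\eta$ is nonincreasing, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Since $\det g_j=1$,
\begin{align*}
\dv_{\hat g}X=n\eta\,(1-y\cdot\nabla\log w)+y\cdot\nabla\eta .
\end{align*}
This tends to $-n\zeta$ locally uniformly. By Proposition \ref{neck} it is nonpositive for $|y|\ge2$. So for each fixed $K\ge2$, the right side of \eqref{poho} is at most
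\begin{align*}
\epsilon^2\Big(-(n-1)\int_{|y|\le K}f_\infty\zeta\,dV_{g_0}+o(1)\Big).
\end{align*}

Since $E$ is trace-free,
\begin{align*}
\langle E,\nabla X\rangle=\frac\eta2\,\big\langle E,\,g_j^{-1}(y\cdot\partial_yg_j)\big\rangle+O(|y|\,|\nabla\eta|\,|E|).
\end{align*}
By \eqref{tail}, the last term contributes $O(\epsilon T^{-\frac n2})=o(\epsilon^2)$. By \eqref{hbound}, \eqref{tail} and $2D+2\le n-2$, the first term contributes $O(\epsilon^2/K)$ on $\{|y|\ge K\}$. On $\{|y|\le K\}$ it contributes $\frac{\epsilon^2}2\big(\int_{|y|\le K}\langle E_H,y\cdot\partial H\rangle+o(1)\big)$.

Divide by $\epsilon^2$, let $j\to\infty$ and then $K\to\infty$. We obtain $\frac12\mathcal Y(H)\le-(n-1)\int f_\infty\zeta$. Finally, testing \eqref{limiteq} with $\zeta$ gives $(n+\Lambda)\int f_\infty\zeta=2\mathcal V(H)+s$.
\end{proof}

\section{Compactness of the solutions}

\begin{proof}[Proof of Theorem \ref{main}]
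Suppose the solutions are not uniformly bounded above. Then we are in the setting of Section \ref{sec4}, and we obtain $H$, $f_\infty$ and $s$ as in Lemma \ref{limit}.

In case (ii), $H=0$. In case (iii), the Taylor coefficients of $h$ of degrees $2$ and $3$ cannot both be small, so $\epsilon\ge c\mu^3$ and $\deg H\le3$. Thus in all three cases Propositions \ref{forms} and \ref{inequality} give $H=0$ and $s=0$. The equation in \eqref{limiteq} then gives $f_\infty=0$, which contradicts the normalization in \eqref{limiteq}. Hence $u\le C$.

Next, $\max u\ge c$. Otherwise, by \eqref{linear} and Lemma \ref{local}(a), a sequence $u/\max u$ would converge to a function $u_0\ge0$ with $u_0\not\equiv0$ and $P_gu_0=0$. This is impossible, because $\int P_gu_0=\frac{n-4}2\int Q_gu_0>0$.

By Lemma \ref{local}(a), $u\ge c$ on some ball of fixed radius. By Lemma \ref{local}(b), $u\ge c$ on $M$. Now \eqref{Ju} and \eqref{Pu} express $P_gu$ as a smooth function of $u,\nabla u,\Delta u$, and Schauder estimates give the $C^l$ bounds.
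\end{proof}

\section{Appendix: Positivity of two quadratic forms}

We prove Proposition \ref{forms}. Put $t=\log|y|$, $m=n-1$ and $k=n-2$. Then $g_0=\sech^2t\,(dt^2+g_S)$ on $\mathbb R\times S^m$, and $\zeta=\tanh t$. A prime denotes $\partial_t$. The weight $\varpi=\zeta\sech^{k-2}t$ satisfies
\begin{align}\label{weights}
\begin{split}
&(\zeta\varpi)'=(2-k\zeta^2)\varpi,\qquad \varpi'+(k-1)\zeta\varpi=\sech^{k-2}t,\\
&\varpi''=\big(k(k-1)\zeta^2-3k+4\big)\varpi .
\end{split}
\end{align}

We regard $H$ as a $t$-dependent trace-free tensor on $S^m$. Consider the metrics $(\cosh t+\frac{\epsilon}{2k}\xi)^{-2}(dt^2+g_S+\epsilon H)$, where the function $\xi$ takes the place of $\sigma$. The Gauss-Codazzi equations and the conformal transformation law show that $S=2kE_H$ is the trace-free part of
\begin{align}\label{lin}
\begin{split}
&-H''+k\zeta H'+\nabla^*\nabla H+2H+2\operatorname{sym}\nabla\dv H\\
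&\qquad+2\operatorname{sym}(dt\otimes\dv H')+\sech t\,(\bar\nabla^2\xi-\xi\,dt^2).
\end{split}
\end{align}
Here $\nabla$ and $\dv$ refer to $S^m$, and $\bar\nabla$ refers to the cylinder. With cylindrical norms and measure,
\begin{align*}
V:=4k^2\mathcal V=\int\varpi|S|^2,\qquad Y:=2k\mathcal Y=\int\sech^kt\,\langle S,H'\rangle .
\end{align*}
Also, $\dv_{g_0}S=0$ means that $\sech^kt\,S$ is divergence-free on the cylinder.

Trace-free symmetric tensors on $S^m$ split orthogonally into three types of modes $T$; see \cite{RO}. Each mode has a degree $\ell\ge2$, and we put $\lambda=\ell(\ell+k)$.
\begin{itemize}
\item[I.] $\dv T=0$ and $\nabla^*\nabla T=(\lambda-2)T$.
\item[II.] $T=2\operatorname{sym}\nabla\beta$ with $\dv\beta=0$. Here $\nabla^*\nabla T=(\lambda-m-2)T$ and $\dv T=-(\lambda-m)\beta$.
\item[III.] $T=\mathring\nabla^2Z$ with $-\Delta Z=\lambda Z$. Here $\nabla^*\nabla T=(\lambda-2m)T$ and $\dv T=-\nu\nabla Z$, where $\nu=\frac km(\lambda-m)$.
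\end{itemize}
The Cartesian components of $T$, $\beta$ and $Z$, respectively, are spherical harmonics of degree $\ell$. If $H$ is homogeneous of degree $d$, then $H$, $\dv H$ and $\dv\dv H$ are given by polynomials of degrees $d$, $d-1$ and $d-2$. Hence $H=\sum q_T(t)T$, where $q_T$ is a combination of functions $e^{dt}$ with $d\le D$ and $d\in\{d_0,d_0+2,\dots\}$. Here $d_0=\ell$, $\ell+1$, $\ell+2$ for the types I, II, III.

Different modes do not interact in $V$ or $Y$. So let $H=q(t)T$ with $\|T\|_{L^2}=1$. In the integrations by parts below we assume that all exponents in $q$ are less than $\frac{n-4}2$, so there are no boundary terms.

\medskip
\noindent\emph{Type I.} Take $\xi=0$. Then $S=(-q''+k\zeta q'+\lambda q)T$, which is divergence-free. By \eqref{weights},
\begin{align*}
Y&=\frac k2\int\zeta\sech^kt\,(q'^2+\lambda q^2),\\
V&=\int\varpi\big((q''-\lambda q)^2+2kq'^2+k\lambda(k\zeta^2-2)q^2\big)\\
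&=\int\varpi\Big(\Big(q''+\frac{\lambda q}{k-1}\Big)^2+\frac{2k(\lambda+k-1)}{k-1}q'^2+\frac{k(k-2)\lambda(\lambda+k-1)}{(k-1)^2}q^2\Big).
\end{align*}

\noindent\emph{Type II.} Take $\xi=0$. Then $S=(-q''+k\zeta q')T+2q'\operatorname{sym}(dt\otimes\dv T)$, which is divergence-free. Since $\|\dv T\|^2=\frac{\lambda-m}2$, we get
\begin{align*}
Y=\frac k2\int\zeta\sech^kt\;q'^2,\qquad V=\int\varpi\big(q''^2+(\lambda+k-1)q'^2\big).
\end{align*}

\noindent\emph{Type III.} Put $\kappa=\lambda/m$ and $e=q''-\kappa q$. Since $\kappa\le\ell^2<d_0^2$, the function $e$ has the same exponents as $q$. We solve
\begin{align*}
-\psi''+k(\zeta\psi)'+\lambda\psi=e .
\end{align*}
The operator on the left maps $e^{it}+e^{(i+2)t}$ to
\begin{align*}
\big(\lambda-i(i+k)\big)e^{it}+\big(\lambda+(i+2)(k-2-i)\big)e^{(i+2)t}.
\end{align*}
The first coefficient vanishes for $i=\ell$, and the second is positive for $i\le D$. So there is a solution $\psi=\vartheta\cosh t$, where $\vartheta$ has exponents in $\{\ell+1,\ell+3,\dots\}$, and $\psi$ has the same top exponent as $q$.

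Put $p=\psi'-k\zeta\psi$, so that $p'=\lambda\psi-e$. Take $\xi=\xi_0(t)Z$ with
\begin{align*}
\xi_0=k\cosh t\,\big(\kappa(\psi+q)-\zeta(p+q')\big),\qquad\text{so that}\qquad\xi_0'=\nu\cosh t\,(p+q').
\end{align*}
Then \eqref{lin} gives
\begin{align*}
S=\lambda\nu\psi Z\Big(dt^2-\frac{g_S}m\Big)+2\nu p\operatorname{sym}(dt\otimes dZ)+\gamma T,\qquad\gamma=p'-k\zeta p-\kappa\psi .
\end{align*}
The two components of the divergence of $\sech^kt\,S$ vanish by the definitions of $p$ and $\gamma$.

Since $\|T\|^2=\lambda\nu\|Z\|^2$, the integral of $|S|^2$ over $S^m$ is $\frac nm\lambda\nu\psi^2+2\nu p^2+\gamma^2$. We have $\gamma+e=k\kappa\psi-k\zeta p$ and $\gamma-e=2p'-(\lambda+\kappa)\psi-k\zeta p$. So \eqref{weights} gives
\begin{align*}
V-\int\varpi e^2&=k\kappa\int\varpi\big(2\psi p'+2p^2+2\zeta p\psi-n\psi^2\big)\\
&=-k\kappa\int\big(2\psi p\sech^{k-2}t+n\varpi\psi^2\big)=0 .
\end{align*}
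Moreover,
\begin{align*}
Y&=\int\sech^kt\;\gamma q'=-\int\sech^kt\;pe=\frac k2\int\zeta\sech^kt\,(p^2+\lambda\psi^2)\\
&=\frac k2\int\varpi\big(\vartheta'^2+(\lambda+k-1)\vartheta^2\big)+\frac{k(k-1)}2\int\zeta\sech^kt\;\vartheta^2 .
\end{align*}

The formulas for $S$ prove part (a). They also show that if $d$ is the top exponent of $q$, then $\|S(t)\|_{L^2(S^m)}$ is comparable to $e^{dt}$ as $t\to\infty$. For type I this uses $\lambda+kd-d^2>0$. So $E_H\in L^2(S^n)$ forces $\deg H<\frac{n-4}2$, as we assumed above.

We have written $V$ and $Y$ as positive combinations of integrals $\int\zeta\sech^Nt\,\phi^2$ with $N=n-4$ or $n-2$. Such an integral is positive when $\phi$ is a single exponential $e^{dt}$ with $0<d<N/2$. This proves (b) when $\deg H\le3$. For $n\le24$ we have $\deg H\le9$, and we use the next lemma.

\begin{lem}\label{hankel}
Let $\phi\ne0$ be a combination of $e^{dt}$ with $d\in\{d_0,d_0+2,\dots\}$, $d\le9$ and $d<N/2$. Then $\int\zeta\sech^Nt\,\phi^2>0$ if $d_0\ge3$ and $N\le22$, or if $d_0=2$ and $N\le19$.
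\end{lem}
\begin{proof}
We may assume $d_0\in\{2,3,4\}$. Put $x=e^{2t}$ and $\phi=e^{d_0t}\pi(x)$. The integral is a positive multiple of $\int_0^\infty(x-1)\pi^2d\varrho$, where $d\varrho=x^{a-1}(1+x)^{-N-1}dx$ and $a=\frac N2+d_0$.

By Heine's formula, the leading minor of order $K$ of this form has the sign of $(-1)^K\pi_K(1)$, where $\pi_K$ is the monic orthogonal polynomial of degree $K$ for $\varrho$. By Rodrigues' formula, this is the sign of the $K$-th derivative of $x^{a+K-1}(1+x)^{K-N-1}$ at $x=1$. Write this derivative as a residue and substitute $x=\frac{1+z}{1-z}$. The sign becomes that of the coefficient of $z^K$ in
\begin{align*}
(1+z)^{M_0}(1-z^2)^b,\qquad M_0=2(d_0+K-1),\qquad b=\frac{N-M_0}2>K-1 .
\end{align*}
For $K=1,2,3,4$ these coefficients are
\begin{align*}
M_0,\qquad\binom{M_0}2-b,\qquad\binom{M_0}3-M_0b,\qquad\binom{M_0}4-\binom{M_0}2b+\binom b2 .
\end{align*}
For $d_0=2$ and $N\le19$, the last three are at least $15-\frac{13}2$, $56-44$ and $210-\frac{405}2$. For $d_0=3$ and $N\le22$, they are at least $28-7$, $120-60$ and $495-330$. For $d_0=4$ only $K\le3$ occurs, with lower bounds $45-6$ and $220-60$.
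\end{proof}

The lemma covers all modes except type I with $\ell=2$. For these modes it covers $V$ when $n\le23$ and $Y$ when $n\le21$. Four matrices of size $4\times4$ remain, indexed by $d,d'\in\{2,4,6,8\}$. Up to positive factors their entries are
\begin{align*}
(d+d')\,I_N(d+d')\,\Gamma(d,d'),\qquad I_N(s)=\int e^{st}\sech^Nt\,dt .
\end{align*}
They are computed from the relation $I_N(s+2)=\frac{N+s}{N-s-2}I_N(s)$. For $Y$ we have $N=n-2$ and $\Gamma=dd'+2n$. For $V$ with $n=24$ we have $N=20$ and
\begin{align*}
7\Gamma=7d^2d'^2+16(d^2+d'^2)+1012\,dd'+23168 .
\end{align*}
For $n=24$ the matrices of $Y$ and $V$ are positive multiples of
\begin{align*}
\begin{pmatrix}8&21&60&200\\21&64&225&960\\60&225&1008&5712\\200&960&5712&45696\end{pmatrix},\qquad
\begin{pmatrix}11&33&110&440\\33&124&545&3000\\110&545&3273&26096\\440&3000&26096&336192\end{pmatrix}.
\end{align*}
Their pivots in Gaussian elimination are $8,\frac{71}8,\frac{3168}{71},1078$ and $11,25,324,\frac{392000}9$. For $Y$ in the two other dimensions, the pivots divided by the first one are
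\begin{align*}
n=22:&\quad1,\quad1.52\ldots,\quad14.3\ldots,\quad1564.3\ldots;\\
n=23:&\quad1,\quad1.29\ldots,\quad8.88\ldots,\quad508.4\ldots.
\end{align*}
All pivots are positive, so the four matrices are positive definite. This completes the proof of Proposition \ref{forms}. \qed

\begin{Remark}
As a check on these formulas, take $\tau=0$ and restrict the combination of $\mathcal Y$ and $\mathcal V$ in Proposition \ref{inequality} to the last block. Continued to real $n$, its determinant vanishes at $n\approx25.406$. This agrees with the value found by a different method in \cite{GKW2}.
\end{Remark}

\end{document}
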